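\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\pp}{\mathbb P}
\newcommand{\ee}{\mathbb E}
\newcommand{\hp}{\widehat{\mathbb P}}
\newcommand{\he}{\widehat{\mathbb E}}
\newcommand{\calf}{\mathcal F}
\newcommand{\cals}{\mathcal S}
\newcommand{\veps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{assume}[equation]{Assumption}

\title{Annealed and quenched stable laws for transient random walks in random environments on $\zz^d$, $d\ge2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the limit laws of Kesten, M.~Kozlov and Spitzer for random walks in i.i.d.\ elliptic environments in every dimension $d\ge2$. We assume Sznitman's condition $(T')$ and a regularity property of the law at one site, which holds, for example, for all semi-algebraic laws. The index $\kappa$ of the stable law is the critical moment of the Green function. In contrast with dimension one, for $\kappa<2$ the limit laws also hold in almost every fixed environment. In this model, stable laws were previously known only for Dirichlet environments, under the annealed measure. The proof rests on a dilation of the environment and does not require knowing the shape of the traps.
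\end{abstract}

\section{Introduction and Statement of Results}

Let $d\ge2$, let $U$ be the set of the $2d$ unit vectors of $\zz^d$, and let $\Delta$ be the set of strictly positive probability vectors indexed by $U$. An \emph{environment} is a family $\omega=(\omega(x,\cdot))_{x\in\zz^d}$ of elements of $\Delta$, which we take to be i.i.d.\ under a measure $P$. The \emph{quenched} law $P^\omega_x$ is the law of the Markov chain $X$ defined by
\[
X_0=x,\qquad P^\omega_x(X_{n+1}=y+e\mid X_n=y)=\omega(y,e),\quad e\in U.
\]
The \emph{annealed} law is $\pp=P\otimes P_0^\omega$.

In dimension one a transient walk may have zero speed \cite{solomon}. Kesten, Kozlov and Spitzer \cite{kks} found its annealed limit laws, which are built from stable laws of an index $\kappa\in(0,2]$. Mayer-Wolf, Roitershtein and Zeitouni \cite{mrz} carried these laws over to Markov environments. Their proof separates two ingredients. One is a regeneration structure. The other is the exact tail of a random series, of the same form as the one giving the Green function, and this tail comes from a renewal theorem. The stable laws are purely annealed: for $\kappa<1$ and $1<\kappa<2$ there is no limit law in a typical fixed environment \cite{pz,peterson,dg}.

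In dimension $d\ge2$ a regeneration structure is still available \cite{sz}. If the environment is uniformly elliptic and satisfies Sznitman's condition $(T')$, the walk has positive speed and Gaussian fluctuations \cite{szn02}; a recent preprint \cite{openai} derives positive speed from directional transience alone. Without uniform ellipticity, a finite set of sites can hold the walk for a time with a polynomial tail, and one expects the laws of \cite{kks} to reappear. The papers \cite{cr,brs,fk,rr} give increasingly sharp criteria for positive speed and polynomial bounds on regeneration times, but such bounds do not yield a stable limit law.

To our knowledge, stable laws have been proved in this model only for Dirichlet environments, under $\pp$. Poudevigne \cite{poudevigne} treated $d\ge3$ and $\kappa\le1$, and Perrel \cite{perrel} obtained stable fluctuations under condition $(T)$. For the related, reversible model of a biased walk among random conductances, see \cite{fk2} and, for quenched results, \cite{fls,das}. In all these cases the relevant trap is a single edge. For a general law this is false \cite{fk}, and there is no renewal equation from which the tail of the trapping time could be read off.

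In this paper we prove the limit laws for a general class of environments, both annealed and quenched.

\medskip\noindent{\bf Basic setup:} We write $|x|$ for the maximum norm, $B_r(x)=\{y\in\zz^d:|y-x|\le r\}$ and $B_r=B_r(0)$. The \emph{level} of $x$ is its first coordinate $x_1$, and $T_j$ is the hitting time of level $j$. The first visit to a set $A$ at a time $\ge0$, respectively $\ge1$, is denoted by $H_A$, respectively $H_A^+$. Let
\[
G(x)=1/P_x^\omega(H_x^+=\infty),\qquad G_A(x)=1/P_x^\omega(H_{A^c}<H_x^+),\qquad G_r(x)=G_{B_r(x)}(x)
\]
be the diagonal Green functions. We omit the argument when $x=0$, and put
\begin{equation}\label{kappa}
\kappa=\sup\{\alpha\ge0:\ E_P(G^\alpha)<\infty\}.
\end{equation}

A time $n\ge1$ is a \emph{regeneration time} if $X_l\cdot e_1<X_n\cdot e_1\le X_{l'}\cdot e_1$ whenever $l<n\le l'$. Suppose that $X_n\cdot e_1\to\infty$ a.s. Then there are infinitely many regeneration times $\tau_1<\tau_2<\cdots$, and we set $\tau_0=0$. The $i$-th \emph{block} is the part of the path between $\tau_{i-1}$ and $\tau_i$. Its \emph{radius} is $\varrho_i=\max_{\tau_{i-1}\le n\le\tau_i}|X_n-X_{\tau_{i-1}}|$. When counting visits we assign the time $\tau_i$ to block $i+1$, so that distinct blocks occupy disjoint sets of levels.

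The event that the walk never visits a negative level has positive probability. Let $\hp$ be $\pp$ conditioned on it. By \cite{sz}, the process $X_{\tau_i+\cdot}-X_{\tau_i}$ has law $\hp$, and it is independent of the path up to $\tau_i$ and of the environment at levels below that of $X_{\tau_i}$. Uniform ellipticity is not needed for this; see \cite[Section 2]{cr}. In particular the blocks are independent, and all but the first have the same law.

Our regularity condition uses the following notion. Let $\zeta$ range over a measurable space and $\xi$ over $(0,\infty)^m$. A measurable function $g(\zeta,\xi)$ is \emph{asymptotically homogeneous} if there is a function $g^\infty(\zeta,\xi)$, positively homogeneous of degree one in $\xi$ and bounded in absolute value by $C|\xi|$, such that for every $K$,
\begin{equation}\label{ah}
g(\zeta,\xi)=g^\infty(\zeta,\xi)+o(s),\qquad
g\bigl(\zeta,(1+\tfrac us)\xi\bigr)=g(\zeta,\xi)+\tfrac us\,g^\infty(\zeta,\xi)+o(1)
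\end{equation}
as $s\to\infty$, uniformly in $\zeta$, $|\xi|\le Ks$ and $|u|\le K$. This is a form of regular variation, written in logarithmic coordinates.

\begin{assume}\label{ass}\leavevmode
\begin{itemize}
\item[(A1)] $\pp(X_n\cdot e_1\to\infty)=1$, and $\ee\exp(\varrho_1^\gamma)<\infty$ for all $\gamma\in(0,1)$.
\item[(A2)] The vector $\omega(0,\cdot)$ has the law of $(e^{-a_e(\zeta,\xi)})_{e\in U}$, where $\zeta$ is a random element and $\xi$ has, given $\zeta$, a density $e^{-\phi(\zeta,\xi)}$ on $(0,\infty)^m$. The functions $\phi$ and $a_e$, $e\in U$, are asymptotically homogeneous, and $\phi^\infty\ge c|\xi|$ for some $c>0$.
\end{itemize}
\end{assume}

Condition (A1) holds, up to a symmetry of the lattice, whenever $(T')$ holds in some direction \cite{szn02}. Under (A2), $(T')$ is in turn equivalent to a polynomial estimate on one finite box \cite[Theorem 1.1]{cr}. Condition (A2) takes the place of the non-arithmetic assumption of \cite{kks,mrz}. It allows singular laws, slowly varying corrections, and dependence between the small entries of $\omega(0,\cdot)$. It holds whenever $\omega(0,\cdot)$ is a semi-algebraic function of finitely many independent uniform variables. This and other examples are given in Section \ref{final}.

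Put
\[
v=\he X_{\tau_1},\quad \bar F(t)=\hp(\tau_1>t),\quad b(y)=\inf\{t\ge0:\bar F(t)\le1/y\},\quad \mu(t)=\he\min(\tau_1,t),
\]
and $\mu=\he\tau_1$. Note that $v_1\ge1$. For $\kappa\in(0,2)$ let $\cals_\kappa$ be the stable random variable with
\[
\log Ee^{i\theta\cals_\kappa}=\int_0^\infty\bigl(e^{i\theta x}-1-i\theta f_\kappa(x)\bigr)\kappa x^{-\kappa-1}\,dx,
\]
where $f_\kappa(x)$ equals $0$, $\min(x,1)$ or $x$ according as $\kappa<1$, $\kappa=1$ or $\kappa>1$. The following theorem is the main result.

\begin{theorem}\label{main}
Let $d\ge2$ and let Assumption \ref{ass} hold. Then $\kappa>0$, and the following convergences in law hold under $\pp$.
\begin{itemize}
\item[(i)] If $\kappa\in(0,1)$, then $\bar F(n)X_n\Rightarrow\cals_\kappa^{-\kappa}\,v$.
\item[(ii)] If $\kappa=1$, then $(X_n-j_nv)/w_n\Rightarrow-\cals_1v$, where $j_n=\max\{j:j\mu(b(j))\le n\}$ and $w_n=b(j_n)/\mu(b(j_n))$.
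\item[(iii)] If $\kappa\in(1,2)$, then $(X_n-nv/\mu)/b(n/\mu)\Rightarrow-\cals_\kappa\,v/\mu$.
\item[(iv)] If $\kappa=2$ and $\he\tau_1^2=\infty$, then $(X_n-nv/\mu)/\tilde b_n\Rightarrow\mathcal N\,v/\mu$, where $\mathcal N$ is standard normal and $\tilde b_n\to\infty$ satisfies $(n/\mu)\he(\tau_1^2;\tau_1\le\tilde b_n)\sim\tilde b_n^2$.
\end{itemize}
In cases (i)--(iii) the same convergence holds under $P_0^\omega$, for $P$-almost every $\omega$.
\end{theorem}

In all remaining cases $\he\tau_1^2<\infty$, by Lemma \ref{tails} below, and the usual central limit theorem holds \cite{szn00}. Theorem \ref{main} is deduced from two statements about regeneration times. The first one also shows that the normalizations above are powers of $n$ up to slowly varying factors.

\begin{proposition}\label{rv}
Let Assumption \ref{ass} hold and let $\kappa<\infty$. Then $\bar F$ is regularly varying at infinity with index $-\kappa$.
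\end{proposition}

\begin{proposition}\label{quenched}
Let Assumption \ref{ass} hold and let $\kappa<2$. For $P$-almost every $\omega$, the L\'evy distance between the laws of $\tau_n/b(n)$ under $P_0^\omega$ and under $\pp$ tends to zero.
\end{proposition}

The main new idea is in the proof of Proposition \ref{rv}. Consider a box that holds the walk for a time $t$, and raise all its transition probabilities, roughly speaking, to the power $1+u/\log t$. Since the trapping time is a ratio of polynomials with positive coefficients, it is multiplied by about $e^u$, whatever the shape of the trap. The density of the environment is raised to about the same power. For the traps that matter this density is $t^{-\kappa+o(1)}$, so it is multiplied by about $e^{-\kappa u}$. In this way estimates with errors $t^{o(1)}$ are turned into a ratio limit theorem.

Section \ref{proofs} has four parts. Subsection \ref{s-exp} contains the estimates with errors $t^{o(1)}$. In Subsection \ref{s-marks} the tail of $\tau_1$ is expressed through quantities attached to boxes of fixed size, and in Subsection \ref{s-dil} these boxes are dilated. Subsection \ref{s-q} proves Proposition \ref{quenched} and completes the proof of the theorem. Two estimates on the geometry of the paths are deferred to the Appendix.

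\section{Proofs}\label{proofs}

Assumption \ref{ass} is in force throughout. The parameter $t$ is large, and $s=\log t$. We build the environment from i.i.d.\ copies $(\zeta_y,\xi_y)$, $y\in\zz^d$, of $(\zeta,\xi)$, and write
\[
a(y)=\max_{e\in U}\log\frac1{\omega(y,e)},\qquad \Phi(A)=\sum_{y\in A}\phi^\infty(\zeta_y,\xi_y).
\]
By \eqref{ah}, an asymptotically homogeneous function satisfies $|g-g^\infty|\le\veps|\xi|+C_\veps$ for every $\veps>0$. Hence $E_Pe^{\theta\phi^\infty}<\infty$ for $\theta<1$. It follows that for every finite set $A$ and some $\eta>0$,
\begin{equation}\label{basic}
P(\Phi(A)>s)\le e^{-s+o(s)},\qquad a(y)\le C\bigl(1+\Phi(\{y\})\bigr),\qquad E_Pe^{\eta a(0)}<\infty.
\end{equation}
By (A1), $\pp(\varrho_1>s^2)$ decays faster than any power of $t$. Since $\hp\le C\pp$, upper bounds for the first block apply to every block.

\subsection{Escape estimates and the exponent $\kappa$}\label{s-exp}

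The next proposition, proved in Appendix \ref{app-a}, says that deep traps are local. This is where $d\ge2$ first enters. The proposition is a variant of Sznitman's atypical quenched exit estimates \cite{szn02} and of their elliptic versions in \cite{cr,brs,fk,rr}. Its consequence, Lemma \ref{tails}, is close to the results of \cite{rr}.

\begin{proposition}\label{escape}
For all $\delta,M>0$ there is $R$ such that, for each $r\ge R$ and all large $t$,
\[
\text{(a)}\ \ P(G>t^\delta G_r)\le t^{-M},\qquad
\text{(b)}\ \ P\Bigl(\max_{|y|=r}P_y^\omega(H^+_{B_r}=\infty)<t^{-\delta}\Bigr)\le t^{-M}.
\]
\end{proposition}

We recall two classical facts. Let $V$ be a finite set with weighted directed edges leading from $V$ to $V$ or to a set of roots, such that a root can be reached from every vertex. A \emph{forest} on $V$ is a choice of one outgoing edge at each vertex of $V$ that creates no cycle. Its weight is the product of its edge weights.
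\begin{itemize}
\item[(F1)] Give the edge from $y$ to $y+e$ the weight $\omega(y,e)$, and let all sites outside $V$ be roots. By Cramer's rule and the matrix-tree theorem, $G_r$ is the total weight of the forests on $B_r\setminus\{0\}$ divided by that of the forests on $B_r$; cf.\ \cite[Chapter 6]{fw}.
\item[(F2)] In a forest sampled proportionally to its weight, the path from $y$ to a root is distributed as the loop erasure of the Markov chain started at $y$ whose transition probabilities are proportional to the edge weights \cite{wilson}.
\end{itemize}

For finite $V\subset\zz^d$ let $I(V)$ be the minimum, over the forests on $V$, of the sum of $a_e^\infty(\zeta_y,\xi_y)$ over their edges $(y,y+e)$. Put $D_r=I(B_r)-I(B_r\setminus\{0\})$. By (F1), for every $\veps>0$,
\begin{equation}\label{trop}
|\log G_r-D_r|\le\veps\Phi(B_r)+C_{\veps,r}.
\end{equation}
Let $\kappa_r\in(0,\infty]$ be the essential infimum of $\Phi(B_r)/D_r$ on $\{D_r>0\}$. Below, $t^{-\infty+o(1)}$ stands for decay faster than any power.

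\begin{lemma}\label{tails}
We have $P(G_r>t)=t^{-\kappa_r+o(1)}$ and $\kappa_r\downarrow\kappa\ge\eta$. Moreover,
\[
P(G>t)=t^{-\kappa+o(1)},\qquad \pp(\tau_1>t)\le t^{-\kappa+o(1)},\qquad \bar F(t)=t^{-\kappa+o(1)}.
\]
\end{lemma}

\begin{proof}
The upper bound on $P(G_r>t)$ follows from \eqref{trop}, \eqref{basic} and $D_r\le\Phi(B_r)/\kappa_r$. For the lower bound let $\kappa'>\kappa_r$. Use as reference measure the law of the $\zeta_y$ times Lebesgue measure in the $\xi_y$, $y\in B_r$. The cone $\{\Phi(B_r)<\kappa'D_r\}$ has positive measure. It is a countable union of dilates, in the variables $\xi_y$, of the set $\{\Phi(B_r)<\kappa',\ D_r>1\}$. This set therefore has positive measure too. On its dilate by the factor $s$, the density is at least $e^{-\kappa's-o(s)}$ and $\log G_r\ge s-o(s)$. This proves the first claim.

Since $G_r$ increases with $r$, the sequence $\kappa_r$ is non-increasing. Since $1/G_r\ge\prod_{i=0}^r\omega(ie_1,e_1)$, we have $\kappa_r\ge\eta$. The bound $G\ge G_r$ and Proposition \ref{escape}(a) now give $P(G>t)=t^{-\lim\kappa_r+o(1)}$, so that $\lim\kappa_r=\kappa$.

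If $\varrho_1\le s^2$ and $\tau_1>t$, then some $x\in B_{s^2}$ is visited at least $t/(2s^2+1)^d$ times. Under $P_0^\omega$ the number of visits to $x$ is dominated by a geometric variable of mean $G(x)$. A union bound gives the upper bounds on $\pp(\tau_1>t)$ and $\bar F(t)$.

It remains to bound $\bar F$ from below, and for this we need traps that can be entered. Fix $r$ with $\kappa_r<\infty$. Call a set $A\ni0$ \emph{accessible} if $P_y^\omega(H_0<H_{A^c})\ge1/2$ for all $y\in A$. If this inequality fails at $y$, then $G_{A\setminus\{y\}}\ge G_A/2$, by the Markov property at $H_y$. Removing sites one at a time, we find an accessible $A\subset B_r$ with $G_A\ge2^{-|B_r|}G_r$. Hence there is a deterministic $A=A(t)\subset B_r$ such that
\[
p:=P(A\text{ is accessible and }G_A\ge t)\ge t^{-\kappa_r-o(1)}.
\]
The environment at levels $\ge j$ is independent of the path up to $T_j$. Translate $A$ so that one of its points of lowest level is at $X_{T_j}$. We see that, with probability at least $p/8$, some site with level in $[j,j+2r]$ is visited at least $t$ times. All these visits belong to one block, and a block of radius $\varrho$ serves at most $2\varrho+2r+1$ values of $j$. Summing over $j\le n$ and letting $n\to\infty$ gives
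\[
p/8\le\he(2\varrho_1+2r+1;\ \tau_1\ge t)\le3s^2\,\hp(\tau_1\ge t)+t^{-\infty+o(1)}.
\]
Finally let $r\to\infty$.
\end{proof}

\subsection{The marked walk and its regeneration structure}\label{s-marks}

From now on $\kappa<\infty$. Fix an integer $k>\max(\kappa,1)$. In this subsection and the next we give the walk independent exponential holding times of mean one, and we \emph{mark} the times of an independent Poisson process of rate $1/t$. A mark is located at the site which the walk occupies at that time. Let
\[
\Psi(t)=\hp(\text{the first block carries at least $k$ marks}).
\]
Given that a block has $n$ steps, it carries at least $j$ marks with probability at most $\min(1,n/t)^j$. For $n\ge t$ and fixed $j$ this probability is bounded away from zero. By Lemma \ref{tails}, uniformly in $i$,
\begin{equation}\label{marks}
\pp(\text{block $i$ carries at least $j$ marks})\le t^{-\min(j,\kappa)+o(1)},\qquad\Psi(t)=t^{-\kappa+o(1)}.
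\end{equation}

For fixed $r$, let $F_x(\omega,t)$ be the $P_0^\omega$-probability that at least $k$ marks fall in $B_r(x)$ and the first of them falls at $x$. Unlike $\Psi$, this quantity does not involve regeneration times. Let $\Lambda_L=\{x:0\le x_1<L,\ |x|\le L^2\}$.

\begin{lemma}\label{count}
There are $r_0$ and $\theta_0>0$ with the following property. If $r\ge r_0$ is fixed and the integer $L=L(t)$ satisfies $\log L/\log t\to\theta\in(0,\theta_0)$, then
\[
\sum_{x\in\Lambda_L}E_PF_x(\omega,t)\sim\frac{L}{v_1}\Psi(t).
\]
\end{lemma}

\begin{proof}
Put $c_0=\min(k-\kappa,\kappa,1)>0$. If $k$ is written as a sum of two or more positive integers $j_i$, then
\begin{equation}\label{split}
\sum_i\min(j_i,\kappa)\ge\kappa+c_0.
\end{equation}
Consider the first $2L$ blocks and the following three events.
\begin{itemize}
\item[(B1)] One of these blocks has radius larger than $s^2$.
\item[(B2)] Together they carry at least $k$ marks, and more than one of them is marked.
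\item[(B3)] One of them carries at least $k$ marks, two of which are at distance more than $r$.
\end{itemize}
The probability of (B1) decays faster than any power of $t$. By independence, \eqref{marks} and \eqref{split}, that of (B2) is at most $L^kt^{-\kappa-c_0+o(1)}$.

For (B3), take $R$ from Proposition \ref{escape} with $\delta=c_0/(2k)$ and $M=\kappa+c_0$, and let $r\ge r_0=2kR$. It is enough to consider the first block. We may assume that its radius is at most $s^2$ and that $G(x)\le t^\delta G_R(x)$ on $B_{s^2}$. The event then requires $k$ distinct marks at sites $x^1,\dots,x^k\in B_{s^2}$, not necessarily distinct, which form a set of diameter larger than $r$.

The expected time spent at $x$ is at most $G(x)$, from any starting point. Counting only the marks at sites where $G<t$, we see that the quenched probability of finding marks at $x^1,\dots,x^k$ is at most
\[
k!\prod_{i=1}^k\min\bigl(1,G(x^i)/t\bigr)\le k!\,t^{k\delta}\prod_{i=1}^k\min\bigl(1,G_R(x^i)/t\bigr).
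\]
By the choice of $r_0$, the sites split into two nonempty groups at distance more than $2R$. The two corresponding products are independent. H\"older's inequality within each group, Lemma \ref{tails} and \eqref{split} bound the expectation of the right-hand side by $t^{-\kappa-c_0/2+o(1)}$. There are $t^{o(1)}$ choices of the sites. Altogether, the union of (B1)--(B3) has probability at most $L^kt^{-\kappa-c_0/2+o(1)}$.

Let $Z$ be the number of $x\in\Lambda_L$ for which the event defining $F_x$ occurs. Let $Z'$ be the number of blocks $i\ge2$ that start below level $L$ and carry at least $k$ marks. By independence and the elementary renewal theorem, $\ee Z'\sim L\Psi(t)/v_1$. Both counts are at most $CL^{2d}$, and both are determined by the first $2L$ blocks.

Suppose that none of (B1)--(B3) occurs. If these blocks carry fewer than $k$ marks, then $Z=Z'=0$. Otherwise all their marks lie in one block and within distance $r$ of each other. In that case $Z=1$ if the first mark lies in $\Lambda_L$, and $Z=0$ if not. So $Z=Z'$ unless the marked block is the first one or starts at a level in $[L-s^2,L)$. At most $s^2+1$ blocks start at such levels. By \eqref{marks},
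\[
\ee|Z-Z'|\le t^{-\kappa+o(1)}+L^{2d+k}t^{-\kappa-c_0/2+o(1)}.
\]
With $\theta_0=c_0/(4d+2k)$ this is $t^{-\kappa+o(1)}=o(L\Psi(t))$.
\end{proof}

\subsection{The tail of the regeneration time}\label{s-dil}

\begin{lemma}\label{ratio}
For every $u\in\rr$, $\ \liminf_{t\to\infty}\Psi(e^ut)/\Psi(t)\ge e^{-\kappa u}$.
\end{lemma}

\begin{proof}
Fix $u$ and $\delta\in(0,1/4)$. Choose $r\ge r_0$ so large that Proposition \ref{escape} applies with this $\delta$ and $M=\kappa+1$. The constants $C_1,C_2,\dots$ may depend on $u$, $k$ and $P$, but not on $\delta$ or $r$. The terms $o(1)$ refer to $t\to\infty$ with $\delta$ and $r$ fixed. They are uniform in $x$ and over the event $\mathcal E_x$ defined below.

\medskip\noindent\emph{Step 1: the environments that matter.}
Fix $x$, and let $B=B_r(x)$ and $\Sigma=B_{r+1}(x)\setminus B$. Let $\mathcal E_x$ be the event that
\begin{equation}\label{good}
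\begin{gathered}
F_x(\omega,t)\ge t^{-\delta},\qquad G(x)\le t^\delta G_r(x),\\
\max_{y\in\Sigma}P_y^\omega(H^+_{B\cup\Sigma}=\infty)\ge t^{-\delta},\qquad\Phi(B\cup\Sigma)\le(\kappa+\delta)s.
\end{gathered}
\end{equation}
We claim that for some $c_\delta>0$ and all large $t$,
\begin{equation}\label{bad}
E_P(F_x;\mathcal E_x^c)\le t^{-\kappa-c_\delta}.
\end{equation}
The last three conditions are handled by Proposition \ref{escape} and \eqref{basic}. For the first, note that $F_x\le\min\bigl(1,|B|\max_{y\in B}G(y)/t\bigr)^k$. So for $\alpha\in(\kappa/k,1)$, Lemma \ref{tails} gives
\[
E_P(F_x;F_x<t^{-\delta})\le t^{-\delta(1-\alpha)}E_P(F_x^\alpha)\le t^{-\kappa-\delta(1-\alpha)+o(1)}.
\]
This proves \eqref{bad}.

Since $F_x\le G(x)/t$, we have $G_r(x)\ge t^{1-2\delta}$ on $\mathcal E_x$. Apply \eqref{trop} and the almost sure inequality $\Phi(B_r)\ge\kappa\max(D_r,0)$, both translated to $x$. We obtain $\Phi(B)\ge\kappa(1-2\delta)s-o(s)$. Thus $B$ uses up nearly all of the amount $(\kappa+\delta)s$ allowed in \eqref{good}, and little is left for $\Sigma$. By \eqref{basic}, almost surely on $\mathcal E_x$,
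\begin{equation}\label{budget}
|\Phi(B)-\kappa s|\le C_1\delta s,\qquad\sum_{y\in\Sigma}a(y)\le C_1\delta s.
\end{equation}

\medskip\noindent\emph{Step 2: the dilation.}
Let $\lambda=1+u/s$ and $t'=t^\lambda=e^ut$. Let $\omega'$ be the environment obtained by replacing $\xi_y$ with $\lambda\xi_y$ for all $y\in B$. On $\mathcal E_x$ these $\xi_y$ are $O(s)$, so \eqref{ah} gives
\begin{equation}\label{power}
\omega'(y,e)=\omega(y,e)^\lambda e^{o(1)},\qquad y\in B,\ e\in U.
\end{equation}
We shall show that on $\mathcal E_x$,
\begin{equation}\label{stable}
F_x(\omega',t')\ge e^{-C_4\delta}F_x(\omega,t).
\end{equation}

For $y,z\in B$, let $Q(y,z)$ be the $P_y^\omega$-probability that there is a mark in $B$ and the first one falls at $z$. Define $Q'$ in the same way from $(\omega',t')$. By the strong Markov property,
\begin{equation}\label{chain}
F_x(\omega,t)=\sum_{y,z_2,\dots,z_k\in B}P_0^\omega(H_B<\infty,\,X_{H_B}=y)\,Q(y,x)Q(x,z_2)\cdots Q(z_{k-1},z_k).
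\end{equation}
The first factor is the same for $\omega$ and $\omega'$. The terms in which some factor $Q$ is less than $t^{-2\delta}$ add up to $O(t^{-2\delta})=o(F_x)$. Hence \eqref{stable} follows from the implication
\begin{equation}\label{qq}
Q(y,z)\ge t^{-2\delta}\quad\Longrightarrow\quad Q'(y,z)\ge e^{-C_3\delta}Q(y,z).
\end{equation}

\medskip\noindent\emph{Step 3: proof of \eqref{qq}.}
Consider forests on $B\cup\Sigma$ with two roots, $\dagger$ and $\infty$. From $y\in B$ there are edges to the sites $y+e$, of weight $\omega(y,e)$, and an edge to $\dagger$, of weight $1/t$. From $y\in\Sigma$ there is an edge to each $z\in B\cup\Sigma$, whose weight is the $P_y^\omega$-probability that the first return to $B\cup\Sigma$ occurs at $z$. There is also an edge from $y\in\Sigma$ to $\infty$, of weight $P_y^\omega(H^+_{B\cup\Sigma}=\infty)$. The weights out of a site of $\Sigma$ add up to one and are not changed by the dilation. By (F2), $Q(y,z)$ is the proportion of the total weight $W$ carried by the forests in which the path from $y$ ends with the edge from $z$ to $\dagger$.

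Write the weight of a forest as $w=w_Bw_\Sigma$, according to the starting points of its edges. Let $w_*$ be the maximum of $w_B$ over all choices of outgoing edges on $B$ with no cycle inside $B$. We complete a maximizing choice to a forest as follows. The site of $\Sigma$ that attains the maximum in \eqref{good} points to $\infty$. The other sites of $\Sigma$ point towards it along a nearest-neighbor spanning tree of $\Sigma$, which is connected because $d\ge2$. By \eqref{good} and \eqref{budget},
\[
W\ge w_*t^{-C_2\delta},\qquad C_2=C_1+1.
\]
Call a forest \emph{light} if $w_B<w_*t^{-(C_2+3)\delta}$, and \emph{heavy} otherwise. There are at most $(2d+1)^{|B|}$ choices of edges on $B$, and the weights $w_\Sigma$ of all choices on $\Sigma$ add up to one. So the light forests have total weight $O(t^{-3\delta}W)$.

By \eqref{power} and $t'=t^\lambda$, the dilation replaces $w_B$ with $w_B^\lambda e^{o(1)}$. The new weight $w'$ of a heavy forest therefore satisfies
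\[
\Bigl|\log\frac{w'}{w\,w_*^{\lambda-1}}\Bigr|=\frac{|u|}s\log\frac{w_*}{w_B}+o(1)\le|u|(C_2+3)\delta+o(1).
\]
The new total weight of the light forests is
\[
O\bigl((w_*t^{-(C_2+3)\delta})^\lambda\bigr)=O\bigl(w_*^{\lambda-1}t^{-3\delta}W\bigr).
\]
Thus the new total weight of all forests is at most $w_*^{\lambda-1}We^{|u|(C_2+3)\delta+o(1)}$. If $Q(y,z)\ge t^{-2\delta}$, the heavy forests counted in $Q(y,z)$ have weight $(1-o(1))Q(y,z)W$. Their new weight is at least $w_*^{\lambda-1}Q(y,z)We^{-|u|(C_2+3)\delta-o(1)}$. Dividing gives \eqref{qq}.

\medskip\noindent\emph{Step 4: change of variables.}
Substituting $\lambda\xi_y$ for $\xi_y$, $y\in B$, we get
\[
E_PF_x(\omega,t')=E_P\Bigl(F_x(\omega',t')\,\lambda^{m|B|}\prod_{y\in B}e^{\phi(\zeta_y,\xi_y)-\phi(\zeta_y,\lambda\xi_y)}\Bigr).
\]
On $\mathcal E_x$ the factor multiplying $F_x(\omega',t')$ equals $\exp(-u\Phi(B)/s+o(1))$, by \eqref{ah}. Restrict the expectation to $\mathcal E_x$ and use \eqref{budget}, \eqref{stable} and \eqref{bad}. This gives
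\[
E_PF_x(\omega,t')\ge e^{-\kappa u-C_5\delta}\bigl(E_PF_x(\omega,t)-t^{-\kappa-c_\delta}\bigr).
\]
Choose $\theta\in(0,\theta_0)$ with $2d\theta<c_\delta$, put $L=\lfloor t^\theta\rfloor$, and sum over $x\in\Lambda_L$. The error terms add up to $o(L\Psi(t))$. Lemma \ref{count}, applied at $t$ and at $t'$ with the same $L$, shows that $\liminf\Psi(t')/\Psi(t)\ge e^{-\kappa u-C_5\delta}$. Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rv}]
Lemma \ref{ratio}, used for both $u$ and $-u$, shows that $\Psi$ is regularly varying with index $-\kappa$. Let $\tilde\tau$ be the duration of the first block in continuous time, and let $g(y)=\he(\tilde\tau^ke^{-y\tilde\tau})$. Differentiating the Poisson distribution function gives
\[
\Psi(1/y)=\frac1{k!}\int_0^{y^k}g(z^{1/k})\,dz.
\]
By the monotone density theorem, $g$ is regularly varying at zero with index $\kappa-k$. By Karamata's Tauberian theorem, $\he(\tilde\tau^k;\tilde\tau\le t)$ is regularly varying with index $k-\kappa$; see \cite[Section 1.7]{bgt} for both theorems. Since $0<\kappa<k$, it follows that $\hp(\tilde\tau>t)$ is regularly varying with index $-\kappa$ \cite[Section VIII.9]{feller}.

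Finally, $\tilde\tau$ is a sum of $\tau_1$ independent standard exponential variables. For each $\veps>0$, the probability that $|\tilde\tau-\tau_1|>\veps\max(\tau_1,t)$ is therefore exponentially small in $t$. Hence $\bar F(t)\sim\hp(\tilde\tau>t)$.
\end{proof}

\subsection{From annealed to quenched laws}\label{s-q}

We return to discrete time and assume that $\kappa<2$. Controlling a quenched variance by means of two walks in the same environment is the method used for the quenched central limit theorem in \cite{bs,bz,ras}, and the martingale indexed by levels follows \cite{bz}. Here the point is that two walks seldom fall into the same deep trap.

Let $\pp^{(2)}$ be the annealed law of two walks $X,X'$ that start at the origin and move independently in the same environment. Let $Y_j$ be the distance between the points at which they first hit level $j$. The following lemma is proved in Appendix \ref{app-b}.

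\begin{lemma}\label{close}
For all $J,\rho\ge1$, $\ \sum_{j=0}^J\pp^{(2)}(Y_j\le\rho)\le C\rho^2J^{2/3}$.
\end{lemma}

Let $\veps=1/100$, let $N$ be a large integer, and put $\beta=N^{-\veps}b(N)=N^{1/\kappa-\veps+o(1)}$. A block is \emph{long} if it has more than $\beta$ steps. For a set $I$ of indices, let $S(I)$ be the total number of steps of the long blocks with index in $I$.

\begin{lemma}\label{variance}
For large $N$, every interval $I\subset[2,N]$ and every Borel set $A\subset\rr$, the variance of $P_0^\omega(S(I)\in A)$ under $P$ is at most $N^{-1/4}$.
\end{lemma}

\begin{proof}
Put $h=\lceil(\log N)^2\rceil$, $J=(N+2)h$ and $p=N^{-1+7\veps}$. By Lemma \ref{tails}, $\bar F(\beta)\le p$. Let $\mathcal O$ be the event that the first $2J$ blocks have radius at most $h$. Then $\pp(\mathcal O^c)=O(N^{-3})$. Let $f$ be the indicator of $\{S(I)\in A\}$, let $\calf_j=\sigma(\omega(x,\cdot):x_1<j)$, and set
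\[
\Delta_j=\ee(f\mid\calf_{j+1})-\ee(f\mid\calf_j).
\]
Since $I$ excludes the first block, $\ee(f\mid\calf_1)=\ee f$.

\medskip\noindent\emph{Step 1: splicing the path at level $j$.}
Let $1\le j\le J$. Apply the definition of regeneration times to the path stopped at $T_j$. This cuts the stopped path into \emph{provisional} blocks, each contained in a true block. On $\mathcal O$ the walk does not go below level $j-2h$ after $T_j$. So provisional and true regeneration times agree up to that level.

In particular, taking $j=J$, we see that on $\mathcal O$ the variable $f$ equals a function of the path up to $T_J$. The quenched law of that path is $\calf_J$-measurable. The variance in question is thus at most $\sum_{j=1}^{J-1}E_P\Delta_j^2+O(N^{-3})$.

Form the sequence consisting of the provisional blocks, followed by the true blocks that start above level $j$. Let $f_j$ be defined as $f$, but from this sequence. The true blocks in it are i.i.d., and independent of $\calf_{j+1}$ together with the path up to $T_j$. The quenched law of the path up to $T_j$ is $\calf_j$-measurable. Therefore $\ee(f_j\mid\calf_{j+1})=\ee(f_j\mid\calf_j)$.

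Let $A_j$ be the event that $\mathcal O$ occurs and a long true block visits a level in $[j-2h,j]$. On $\mathcal O\setminus A_j$ the two sequences differ only in that one run of at most $2h+1$ blocks, none of them long, is replaced by another such run. The later indices are shifted by at most $2h+1$. So $f\ne f_j$ forces a long true block to appear in the new sequence within distance $2h+1$ of an endpoint of $I$. Given $\calf_{j+1}$, this has probability at most $Chp$. It follows that
\begin{equation}\label{delta}
E_P\Delta_j^2\le C\Bigl(E_P\bigl(P_0^\omega(A_j)^2\bigr)+h^2p^2+N^{-3}\Bigr).
\end{equation}

\medskip\noindent\emph{Step 2: two walks and one trap.}
Take $R$ from Proposition \ref{escape} with $\delta=\veps$ and $M=2d+3$. Call a site $x$ \emph{deep} if $G_R(x)\ge N^{-2\veps}\beta$. By Lemma \ref{tails} this has probability at most $N^{-1+3\kappa\veps+o(1)}$. Hence, with $\rho=20h^2$, a given box of radius $\rho$ contains a deep site with probability at most $p$.

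On $A_j$ some site $x\in B_{N^2}$ with level in $[j-4h,j+2h]$ is visited at least $\beta/(2h+1)^d$ times. Outside an event of probability $O(N^{-3})$, every site of $B_{N^2}$ visited that often is deep. This follows from the geometric bound on the number of visits and from Proposition \ref{escape}(a).

If $j\le5h$, then $x\in B_\rho$, and so $\pp(A_j)\le p+O(N^{-3})$. If $j>5h$, put $j'=j-5h$. Then $x$ is within distance $\rho$ of $X_{T_{j'}}$, and $B_R(x)$ lies at levels $\ge j'$. Now run two walks in the same environment and condition on their paths up to their hitting times of level $j'$. The environment at levels $\ge j'$ is still i.i.d. For each walk, a deep site as above exists with conditional probability at most $p$. These two events are independent when $Y_{j'}>3\rho$. Therefore
\[
E_P\bigl(P_0^\omega(A_j)^2\bigr)\le p^2+p\,\pp^{(2)}(Y_{j'}\le3\rho)+O(N^{-3}).
\]
Insert these bounds in \eqref{delta}, sum over $j$, and use Lemma \ref{close}. The variance is at most
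\[
C\bigl(Jh^2p^2+hp+p\rho^2J^{2/3}+JN^{-3}\bigr)=N^{-1/3+7\veps+o(1)}\le N^{-1/4}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{quenched}]
Let $N$ range over the powers of two. Choose $O(N^{1/5})$ integers $N/2=n_0<n_1<\dots<n_l=N$ with gaps at most $N^{4/5}$. Let $I$ be one of the intervals $[2,n_i]$ or $(n_i,n_{i+1}]$. Apply Lemma \ref{variance} and Chebyshev's inequality to the open and closed half-lines ending at $\lceil\log N\rceil$ equally spaced quantiles of the annealed law of $S(I)$. Outside an event of $P$-probability $N^{1/5-1/4+o(1)}$, the quenched and annealed distribution functions of $S(I)$ differ by at most $2/\log N$, uniformly and for all these $I$. By the Borel--Cantelli lemma, for almost every $\omega$ this holds for all large $N$.

Next consider the blocks that are not long. For $2\le n\le N$ let
\[
M_n=\tau_n-\tau_1-S([2,n])-(n-1)\he(\tau_1;\tau_1\le\beta).
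\]
This is a sum of centered i.i.d.\ variables, and by Lemma \ref{tails},
\[
\ee M_N^2\le N\beta^{2-\kappa+o(1)}=N^{-\veps(2-\kappa)+o(1)}b(N)^2.
\]
By Kolmogorov's inequality and the Borel--Cantelli lemma, $\max_{n\le N}|M_n|/b(N)\to0$ almost surely under $\pp$. The same is then true under $P_0^\omega$ for almost every $\omega$.

Let $n\in(n_i,n_{i+1}]$. The annealed probability that $S((n_i,n_{i+1}])>0$ is at most $N^{4/5}\bar F(\beta)\to0$. By the first paragraph the quenched probability also tends to zero, uniformly in $i$. Thus, under both measures,
\[
\frac{\tau_n-S([2,n_i])-(n-1)\he(\tau_1;\tau_1\le\beta)}{b(N)}\longrightarrow0
\]
in probability as $n\to\infty$. The ratio $b(N)/b(n)$ is bounded, and the two distribution functions of $S([2,n_i])$ are uniformly close. The proposition follows.
\end{proof}

\paragraph{Completion of the proof of Theorem \ref{main}.}
We saw in Lemma \ref{tails} that $\kappa>0$. Let $\kappa<2$, and let $A(j)$ equal $0$, $j\mu(b(j))$ or $j\mu$ according as $\kappa<1$, $\kappa=1$ or $\kappa>1$. Proposition \ref{rv} and the classical theorem on sums of i.i.d.\ variables \cite[Section XVII.5]{feller} give
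\begin{equation}\label{taulim}
\bigl(\tau_j-A(j)\bigr)/b(j)\Rightarrow\cals_\kappa
\end{equation}
under $\pp$. By Proposition \ref{quenched} the same holds under $P_0^\omega$ for almost every $\omega$.

Let $\nu(n)=\max\{j:\tau_j\le n\}$. By (A1), almost surely $|X_n-\nu(n)v|\le\nu(n)^{1/2+o(1)}$, which is negligible in (i)--(iii). It remains to invert \eqref{taulim}, under either measure, using $\{\nu(n)<j\}=\{\tau_j>n\}$.

If $\kappa<1$ and $j=\lceil x/\bar F(n)\rceil$ with $x>0$, then $b(j)\sim x^{1/\kappa}n$. The probability of $\{\nu(n)<j\}$ thus tends to that of $\{\cals_\kappa^{-\kappa}<x\}$. If $\kappa\in(1,2)$ and $j=\lceil(n+xb(n/\mu))/\mu\rceil$, it tends to that of $\{-\cals_\kappa<x\}$. This proves (i) and (iii).

Let $\kappa=1$. Then $\mu(t)=\int_0^t\bar F$ is slowly varying and $t\bar F(t)=o(\mu(t))$. Hence $w_n=o(j_n)$ and $w_n=n^{1+o(1)}$. For $j\sim j_n$ we have $b(j)\sim b(j_n)$, and so
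\[
A(j)-A(j_n)=(j-j_n)\mu(b(j))+j_n\int_{b(j_n)}^{b(j)}\bar F=(j-j_n)\mu(b(j))+o(b(j_n)).
\]
Taking $j=j_n+1$ shows that $n-A(j_n)=o(b(j_n))$. Taking $j=\lceil j_n+xw_n\rceil$ then gives $(n-A(j))/b(j)\to-x$, and (ii) follows.

In case (iv), $\he(\tau_1^2;\tau_1\le t)$ is slowly varying by Proposition \ref{rv}. So $\tau_1$ belongs to the domain of attraction of the normal law, and we argue as for (iii). Here $X_n-\nu(n)v=O(\sqrt n)$ in probability, by Kolmogorov's inequality, while $\tilde b_n/\sqrt n\to\infty$. \qed

\section{Summary and Final Remarks}\label{final}

The proof gives the variational formula
\begin{equation}\label{var}
\kappa=\inf_r\ \operatorname*{ess\,inf}_{\{D_r>0\}}\ \Phi(B_r)/D_r,
\end{equation}
so $\kappa$ is the least cost per unit depth of a finite trap. We never needed to know which traps are optimal, or whether the infimum is attained.

We now check Assumption \ref{ass} in several cases. Linear functions of $\xi$ with bounded coefficients are asymptotically homogeneous. So are bounded functions that are uniformly continuous in $(e^{-\xi_1},\dots,e^{-\xi_m})$, uniformly in $\zeta$. The class is closed under linear combinations and under $(g_1,g_2)\mapsto\log(e^{g_1}+e^{g_2})$. One may always enlarge $m$ by adding independent exponential coordinates. It follows that (A2) holds for uniformly elliptic laws and is preserved by finite mixtures. It also holds in the following cases.

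\begin{itemize}
\item[(a)] \emph{Densities of Dirichlet type.} Let $\omega(0,\cdot)$ have a density $f(p)\prod_ep_e^{\alpha_e-1}$, where $\alpha_e>0$ and $f$ is continuous and positive on the closed simplex. Take for $\zeta$ the index of the largest entry, and put $\xi_e=\log(p_\zeta/p_e)$ for $e\ne\zeta$. The factor $f$ does not affect $\kappa_r$. By Tournier's computation for Dirichlet laws \cite{tournier}, $\kappa=2\sum_e\alpha_e-\max_i(\alpha_{e_i}+\alpha_{-e_i})$ when (A1) holds.

\item[(b)] \emph{Normalized weights.} Let $\omega(0,e)=W_e/\sum_{e'}W_{e'}$, with independent bounded weights $W_e>0$. Suppose that the distribution function $F_e$ of $W_e$ is continuous, strictly increasing until it reaches one, and regularly varying at zero with positive index. Take $\xi_e=-\log F_e(W_e)$.

\item[(c)] \emph{Semi-algebraic laws.} Let $\omega(0,\cdot)=p(Y)$, where $Y$ is uniform on $(0,1)^m$ and $p:(0,1)^m\to\Delta$ is semi-algebraic or, more generally, globally subanalytic. By \cite[Theorem 1.5]{cm}, up to a null set the cube splits into finitely many pieces with the following property. Each piece is the image, under an analytic isomorphism, of a set $V\times(0,1)^{m-l}$, where $V$ has compact closure in $(0,1]^l$. In these coordinates $z$, each $p_e$ and the absolute value of the Jacobian is a monomial, with real exponents, times a uniformly continuous function bounded away from zero and infinity. Take for $\zeta$ the piece together with $z_1,\dots,z_l$, and put $\xi_j=-\log z_{l+j}$. Integrability of the Jacobian gives $\phi^\infty\ge c|\xi|$.
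\end{itemize}

A simple sufficient condition for (A1) is that $\omega(0,e_1)\ge\theta\,\omega(0,-e_1)$ a.s., for some $\theta>1$. The steps in the directions $\pm e_1$ can then be coupled to dominate those of a biased simple random walk. So the number of such steps before $\tau_1$ has an exponential tail. Under $\pp$, each first visit to a site is followed by such a step with a fixed positive probability. Hence the number of sites visited up to $\tau_1$, which bounds $\varrho_1$, has an exponential tail as well.

In particular, take any law satisfying (A2) and redistribute the mass $p_{e_1}+p_{-e_1}$ between these two directions in the ratio $2:1$. The resulting law satisfies Assumption \ref{ass}. If we start from a Dirichlet law, then $\kappa<\infty$, because the edge $\{0,e_2\}$ is a trap. By \eqref{var}, multiplying the Dirichlet parameters by a constant multiplies $\kappa$ by that constant. So every value of $\kappa$ occurs.

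Three questions are not settled here. We have not shown that (A1) can be weakened to directional transience. We have not proved a quenched law for $\kappa=2$. Finally, the method does not identify the slowly varying function $t^\kappa\bar F(t)$.

\appendix
\section*{Appendix}

\section{Proof of Proposition \ref{escape}}\label{app-a}

After a reflection we may assume that $v_2\ge0$. Since $v_1>0$, neither $e_2$ nor $e_1-e_2$ is parallel to $v$. A \emph{rail} is an infinite path $\pi_0,\pi_1,\dots$ whose steps either all equal $e_2$, or alternate between $e_1$ and $-e_2$.

\begin{lemma}\label{rails}
For all $\delta,M>0$ there is $N$ with the following property. Let $S$ be a finite set, and let $y^1,\dots,y^N$ be the starting points of disjoint rails that do not meet $S$ after time zero. Then for all large $t$,
\[
P\Bigl(\max_{i\le N}P^\omega_{y^i}(H_S^+=\infty)<t^{-\delta}\Bigr)\le t^{-M}.
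\]
\end{lemma}

\begin{proof}
The walk will escape by following a rail and then a long tube in the direction of $v$. Put $n=\lfloor s^{1/4}\rfloor$ and $l=\lfloor s^{4/5}\rfloor$. Choose $z\in\zz^d$ with $|z-nv|\le1$, fix an integer $K\ge|v|+\he\varrho_1+2$, and let
\[
Y(y)=-\log P_y^\omega\bigl(\text{the walk hits $y+z$ before leaving }B_{Kn}(y)\bigr).
\]

\medskip\noindent\emph{One box.}
By the fourth moment inequality for sums of independent variables, with $\pp$-probability $1-O(1/n)$ we have $|X_{\tau_n}-z|\le n^{3/4}$ and $\varrho_1+\dots+\varrho_n\le Kn$. Let $\mathcal D$ be the set of environments in which the walk reaches $B_{n^{3/4}}(z)$ before leaving $B_{Kn}$ with probability less than $1/2$. Then $P(\mathcal D)=O(1/n)$.

Let $a_*=\max_{y\in B_{Kn}}a(y)$. By \eqref{basic}, $\|a_*\|_4\le C\log n$. Off $\mathcal D$ we force the walk along a shortest path to $z$ once it reaches $B_{n^{3/4}}(z)$. On $\mathcal D$ we force it from the start. This gives
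\[
Y(0)\le\log2+dn^{3/4}a_*+dKn\,a_*\mathbf 1_{\mathcal D},\qquad\text{hence}\qquad\|Y(0)\|_2\le Cn^{3/4}\log n.
\]
Also, $Y(0)$ is at most the sum of $a(y)$ over a fixed set of $dKn$ sites. So for each fixed $q$, $E_Pe^{2qY(0)/n}$ is bounded as $n\to\infty$. The inequality $e^x\le1+xe^x$ and the Cauchy--Schwarz inequality yield
\[
E_Pe^{qY(0)/n}\le1+C_qn^{-1/4}\log n.
\]

\medskip\noindent\emph{One tube.}
The \emph{tube} from $y$ is the union of the boxes $B_{Kn}(y+iz)$, $0\le i<l$. Its \emph{cost} is $Y^*(y)=\sum_{i<l}Y(y+iz)$. The walk goes from $y$ to $y+lz$ inside the tube with probability at least $e^{-Y^*(y)}$. Terms whose indices agree modulo $q=4K+1$ are independent. By H\"older's inequality,
\[
E_Pe^{Y^*(y)/n}\le\exp(Cln^{-1/4}\log n)=e^{o(s/n)},
\]
since $4/5-1/16<3/4$. Therefore $P(Y^*(y)>\delta s/4)\le e^{-\delta s/(5n)}$ for large $t$.

\medskip\noindent\emph{Many tubes.}
Let $\pi$ be one of the rails. Its direction is not parallel to $v$, and $z/n\to v$. So if $K'$ is a large constant integer, the tubes from the points $\pi_{jK'n}$, $1\le j\le n^2$, are disjoint from each other and from $S$ for large $t$. The probability that all of them cost more than $\delta s/4$ is at most $e^{-\delta ns/5}$.

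The endpoint $y'$ of any of these tubes has level at least $s^{21/20}/2$. A walk can go below its initial level only during its first block. By (A1) and Markov's inequality,
\[
P\bigl(P_{y'}^\omega(H_S<\infty)>1/2\bigr)\le2\,\pp(\varrho_1\ge s^{21/20}/3)\le Ce^{-s^{1.01}}.
\]
Thus, outside an event whose probability decays faster than any power of $t$, each rail has a point $y$ among its first $K'n^3+1$ points with $P_y^\omega(H_S=\infty)\ge t^{-\delta/4}/2$.

\medskip\noindent\emph{Many rails.}
Since $n^3=o(s)$, \eqref{basic} gives
\[
P\Bigl(\sum_{i<K'n^3}a(\pi_i)>\delta s/4\Bigr)\le C^{n^3}e^{-\eta\delta s/4}\le t^{-\eta\delta/5}.
\]
These events are independent for disjoint rails. Choose $N$ with $N\eta\delta/5>M+1$. With probability at least $1-t^{-M}$, one of the rails can be followed up to its point $y$ with quenched probability at least $t^{-\delta/4}$. The walk started on this rail then avoids $S$ after time zero with probability at least $t^{-\delta/2}/2\ge t^{-\delta}$.
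\end{proof}

We now prove the proposition. Take $N$ from Lemma \ref{rails} for the parameters $\delta/2$ and $M+1$, and let $R=3N$. For part (b), apply the lemma to $S=B_r$ and to rails in the direction $e_2$ that start on the face $\{y_2=r\}$ of $B_r$.

For part (a) it is enough to take $r=R$, since $G_r$ increases with $r$. Let $\Gamma$ be a self-avoiding path from $0$, stopped at its first site $y\notin B_R$. We claim that $N$ disjoint rails avoiding $0$ start on $\Gamma$. If $|y_i|\ge N$ for some $i\ne2$, choose $N$ points of $\Gamma$ with distinct nonzero $i$-th coordinates, and use rails in the direction $e_2$. Otherwise $|y_1+y_2|>2N$. Then choose $N$ points $x$ of $\Gamma$ with distinct, even, nonzero values of $x_1+x_2$, and use alternating rails. Along such a rail $x_1+x_2$ takes only its initial value and the next integer. This proves the claim.

There are finitely many paths $\Gamma$, say $C_R$. By Lemma \ref{rails}, with probability at least $1-t^{-M}$ each of them contains a point $x\ne0$ with $P_x^\omega(H_0=\infty)\ge t^{-\delta/2}$.

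The walk leaves $B_R$ before returning to $0$ with probability $1/G_R$. Consider the loop erasure of its path up to the exit time. For some $\Gamma$, the walk visits all sites of $\Gamma$ before returning to $0$ with probability at least $1/(C_RG_R)$. With $x\in\Gamma$ as above, for large $t$,
\[
\frac1G\ge P_0^\omega(H_x<H_0^+)\,P_x^\omega(H_0=\infty)\ge\frac{t^{-\delta/2}}{C_RG_R}\ge\frac{t^{-\delta}}{G_R}.
\]
This proves (a). \qed

\section{Proof of Lemma \ref{close}}\label{app-b}

The argument is in the spirit of the intersection estimates of \cite{bz,ras}. Let two walks in the same environment start at arbitrary points $x,x'$ of level zero. We first show that, for some $c>0$ and all $J\ge1$, the following event has annealed probability at least $cJ^{-2/3}$:
\begin{equation}\label{sep}
\text{neither walk goes below level $0$ before reaching level $J$, and $Y_j\ge c\sqrt j$ for all $j\le J$.}
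\end{equation}

Let $\ell(y)=y_2-y_1v_2/v_1$. Under $\hp$ the variable $\ell(X_{\tau_1})$ is centered and has finite variance. It is not constant, because the first block can consist of the step $e_1$, or of the steps $e_2,e_1$. By Donsker's theorem and the law of large numbers for the regeneration levels, the process $n^{-1/2}\ell(X_{T_{\lfloor nu\rfloor}})$, $0\le u\le1$, converges under $\hp$ to a non-degenerate Brownian motion. Moreover, with probability tending to one, every site visited before $T_n$ lies within distance $n^{1/4}$ of the first visited site of the same level. Indeed, the two sites belong to the same block.

Let $M\ge2$ and $r$ be integers. Suppose that the two walks start at a common level, at points whose second coordinates differ by at least $r$. Run them until they have advanced $(Mr)^2$ levels. We say that they complete an \emph{$r$-stage} if the following hold:
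\begin{itemize}
\item neither walk goes below the initial level, and the two paths are disjoint;
\item the second coordinates of their hitting points of each level differ by at least $r/2$, and by at least $Mr$ at the last level.
\end{itemize}
Since the paths are disjoint, this event has the same probability as for two walks in independent environments.

Condition each of these independent walks never to go below its initial level, which costs a constant factor, and apply the invariance principle with $n=(Mr)^2$. As $r\to\infty$, the lower limit of the probability of an $r$-stage is at least a constant times the probability that a Brownian motion of fixed variance, started at $1/M$, stays above $1/(2M)$ on $[0,1]$ and ends above $1$. By the reflection principle this lower limit is at least $c_1/M$, with $c_1>0$ independent of $M$. Fix $M$ with $c_1/M>M^{-4/3}$. Then fix $r_1$ such that an $r$-stage has probability at least $M^{-4/3}$ for all $r\ge r_1$.

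Assume without loss of generality that $x_2\ge x_2'$. With probability bounded away from zero, the first walk makes $r_1$ steps $e_2$ followed by a step $e_1$, and the second walk makes a step $e_1$. From there we require successive stages with $r=r_1,Mr_1,M^2r_1,\dots$. They use disjoint slabs of the environment, so the lower bounds multiply. At most $1+\log J/(2\log M)$ stages are needed to reach level $J$, which gives probability at least $cJ^{-2/3}$. The levels covered by the $r$-stage are at most $2(Mr)^2$, so $Y_j\ge r/2\ge c\sqrt j$ at those levels. This proves the bound for \eqref{sep}.

Now start both walks at the origin. For $0\le j\le J$, let $E_j$ be the event that $Y_j\le\rho$ and that the walks, after hitting level $j$, satisfy \eqref{sep} with levels counted from $j$. The environment at levels $\ge j$ is independent of the two paths up to these hitting times. Hence
\[
\pp^{(2)}(E_j)\ge cJ^{-2/3}\,\pp^{(2)}(Y_j\le\rho).
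\]
If $E_j$ and $E_{j'}$ both occur and $j<j'$, then $c\sqrt{j'-j}\le\rho$. So at most $1+\rho^2/c^2$ of these events occur together. Summing over $j$ proves the lemma. \qed

\end{document}
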